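\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathds{R}}
\newcommand{\C}{\mathds{C}}
\newcommand{\Z}{\mathds{Z}}
\newcommand{\TT}{\mathds{T}}
\newcommand{\one}{\mathds{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

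\begin{document}

\title{\bf Ballistic Transport through Time-Dependent Square Integrable Potentials on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Schr\"odinger equation on the line with a potential which depends arbitrarily on time and whose spatial $L^2$ norm is bounded in mean square. We prove that a fast wave packet, released at a typical time, keeps the position and momentum distributions of a free one, up to an error which is small uniformly in the length of the time interval. As a consequence, ballistic motion and Lebesgue quasi-energy spectrum survive every square integrable quasi-periodic perturbation, without assumptions of smoothness, smallness or non-resonance. The exponent $2$ is optimal.
\end{abstract}

\section{Introduction}

A potential which decays fast enough at infinity cannot stop a quantum particle. For static potentials on the line the borderline is known to be square integrability. Much less is understood for driven systems, where the energy is not conserved and no ordinary differential equation describes the scattering states.

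We consider the equation
\begin{equation}\label{eq}
i\partial_t\psi=-\partial_x^2\psi+V(x,t)\psi\,,\qquad x\in\R\,,
\end{equation}
with a real potential, about which we assume only that $\int V(x,t)^2dx$ is bounded on average over time. We show that such a potential is transparent to fast particles, however long it acts on them, and to particles of any speed if it is small.

The static problem goes back to Simon, who asked in 1994 what becomes of the spectrum when $|V(x)|\le C(1+|x|)^{-\alpha}$ with $1/2<\alpha<1$ and nothing is assumed on the derivatives (see the survey \cite{DeK}). Christ and Kiselev \cite{CK1} and Remling \cite{R} proved that the absolutely continuous spectrum is preserved, and Deift and Killip \cite{DK} extended this to all $V\in L^2$. On the dynamical side, Christ and Kiselev \cite{CK2} constructed modified wave operators for $V\in L^q$, $q<2$, and Denisov \cite{D2} obtained time-averaged asymptotics and ballistic motion for $V\in L^2$.

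For time-dependent potentials the classical theory needs more. Yajima \cite{Y1} and Howland \cite{H} treated short-range potentials periodic in time. Kitada and Yajima \cite{KY} allowed long-range potentials with decaying derivatives; see also \cite{DG}. Recent work on general time dependence in one dimension \cite{SS} again requires short range. To our knowledge the version of Simon's problem with general time dependence has remained open. Even for a quasi-periodic potential subject only to $|V(x,t)|\le C(1+|x|)^{-\alpha}$, we know of no $\alpha<1$ for which ballistic motion or absolutely continuous spectrum had been established.

\subsection{Set up}

Let $\cH=L^2(\R)$, $p=-i\partial_x$ and $U_0(t)=e^{-itp^2}$. All potentials are real. If $V\in L^2(\R\times I)$ for every bounded interval $I$, then \eqref{eq} has a unitary propagator $U(t,s)$ on $\cH$ (see \cite{Y2} and Appendix \ref{app}). For a unit vector $\f\in\cH$ and $K\in\R$ we set
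$$
\f_K:=e^{iKx}\f\,.
$$
We release this packet at a time $s$ and measure an observable $Q$ at a later time $T$. The operators to be compared are then
$$
Q(T,s):=U(s,T)\,Q\,U(T,s)\,,\qquad Q^0(T,s):=U_0(s-T)\,Q\,U_0(T-s)\,.
$$

A quasi-periodic potential is given by a function $v\in L^2(\R\times\TT^\nu)$, where $\TT=\R/2\pi\Z$ and $\nu\ge2$, and by a vector $\omega\in\R^\nu$ with $\omega_1>0$. We put $V_\theta(x,t):=v(x,\theta+\omega t)$ and denote its propagator by $U_\theta$. Let $\tau:=2\pi/\omega_1$ and identify $\TT^{\nu-1}$ with $\{\theta_1=0\}$. The generalised Floquet operator of Jauslin and Lebowitz \cite{JL} is the unitary operator $\cU$ on $L^2(\TT^{\nu-1};\cH)$ defined by
$$
(\cU F)(\theta+\omega\tau):=U_\theta(\tau,0)F(\theta)\,.
$$

Throughout, Haar measures are normalised and scalar products are antilinear in the first entry. The symbol $\one(\cdot)$ stands for an indicator function or the corresponding spectral projection. We write $\|V\|_2$ for the norm of $L^2(\R^2)$, and $\|\cdot\|_{\HS}$, $\|\cdot\|_1$ for the Hilbert--Schmidt and trace norms. The submatrix of $M$ with rows in $I$ and columns in $J$ is $M_{IJ}$.

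\subsection{Main result}

\begin{theorem}
For every unit vector $\f\in\cH$ and every $\e>0$ there is $\eta>0$ with the following property. Let $K\in\R$, $T>0$ and
\begin{equation}\label{hyp}
\frac1T\int_0^T\!\!\int_\R V(x,t)^2\,dx\,dt\le\eta\,(1+|K|)\,.
\end{equation}
Then, for every $y\in\R$, and for both $Q=\one(x>y)$ and $Q=\one(p>y)$,
\begin{equation}\label{main}
\frac1T\int_0^T\big\|\big(Q(T,s)-Q^0(T,s)\big)\f_K\big\|^2\,ds\le\e\,.
\end{equation}
\end{theorem}

The essential point is that $\eta$ does not depend on $T$. If $\sup_t\int V^2dx<\infty$, then \eqref{hyp} holds for all $T$ at once when $|K|$ is large. This covers $|V(x,t)|\le C(1+|x|)^{-\alpha}$ with any $\alpha>1/2$. It also covers $V_0(x-c(t))$ with $V_0\in L^2$ and an arbitrary measurable trajectory $c$.

For quasi-periodic potentials the average over $s$ becomes the usual average over the observation time.

\begin{corollary}
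For every real $v\in L^2(\R\times\TT^\nu)$ and every $\omega$ as above the following hold.

\smallskip\noindent{\bf (a)} The motion is ballistic: for every unit vector $\f$ and every $\de>0$,
$$
\lim_{|K|\to\infty}\ \sup_{T\ge1}\ \int_{\TT^\nu}d\theta\,\frac1T\int_0^T\big\|\one\big(|x-2Kt|>\de|K|T\big)\,U_\theta(t,0)\f_K\big\|^2dt=0\,.
$$

\noindent{\bf (b)} The absolutely continuous part of $\cU$ has infinite multiplicity at almost every point of the unit circle.
\end{corollary}

\subsection{Discussion and summary}

The space $L^2$ cannot be replaced by any $L^q$ with $q>2$. Indeed, for each $\alpha<1/2$ there are static potentials of size $O(|x|^{-\alpha})$ with pure point spectrum \cite{KU,KLS}, and for them no state escapes to infinity. The average over $s$ cannot be dropped either, since for large $T$ condition \eqref{hyp} allows a barrier which acts for a bounded time and reflects one given packet. Nor can singular spectrum be excluded in (b), because it occurs already for static $L^2$ potentials \cite{DeK}.

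In the extended phase space each driving frequency plays the role of a further space dimension, and Becker and Yang \cite{BY} have recently shown that Simon's $L^2$ conjecture fails in every dimension $d\ge2$. So a negative answer was conceivable here too. The proof of Deift and Killip offers no direct help. It rests on the Zakharov--Faddeev trace formula \cite{ZF} for the transmission coefficient at fixed energy, whereas two rationally independent frequencies already give a dense set of thresholds, and a general $V$ gives no stationary problem at all.

We work instead in the time domain. We fill all the momenta above a level $k$ with independent fermions and study the amplitude for this Fermi sea to remain unexcited. By Galilean invariance the amplitude is a bounded analytic function of $k$ in the upper half-plane, and it obeys a sum rule. Trace inequalities obtained by continuing a time-dependent evolution in a parameter were used by Denisov \cite{D1,D3}, who derived bounds for almost every value of a coupling constant, and our Lemma \ref{sumrule} is of the same kind. The Green function attached to the Fermi sea is a finite-time version of the one in the inverse scattering theory of the KP-I equation \cite{M,Z}.

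The sum rule counts excited states. To say something about a single packet, we must know that packets released at different times occupy different states, and are not returned again and again to the same few. This is the main difficulty. We overcome it by the maximum principle, applied to a minor of the Green matrix whose order is proportional to $T$.

We do not construct wave operators, and we do not prove that the momentum has a limit as $t\to\infty$. For a large potential, the Theorem gives no information on slow packets.

\medskip

In Section \ref{sec:sea} we prove the sum rule and deduce a bound on the transfer of momentum. In Section \ref{sec:orth} we show that packets released at successive times are almost orthogonal. The two facts are combined in Section \ref{sec:proof}, where a lens transformation turns the bound on the momentum into one on the position. Appendix \ref{app} collects the elementary properties of the propagator which we need.

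\section{The transfer of momentum}\label{sec:sea}

We identify a family $u=(u_1,\dots,u_n)$ of vectors with the operator from $\C^n$ to $\cH$ which sends the $j$-th basis vector to $u_j$. Its Gram matrix is $u^*u$, and $\|u\|_{\HS}^2=\sum_j\|u_j\|^2$. For $0<\de<1$ let
$$
\|u\|_{(\de)}:=\max\big\{\|uE\|_{\HS}:\ E\text{ an orthogonal projection in }\C^n\text{ of rank at most }\de n\big\}\,.
$$
The square of this quantity is the sum of the $\lfloor\de n\rfloor$ largest eigenvalues of $u^*u$. It is a seminorm, bounded by $\|u\|_{\HS}$, and it does not increase when the $u_j$ are multiplied by numbers of modulus at most one. For an orthonormal family it is at most $\sqrt{\de n}$.

\begin{prop}\label{transfer}
Let $V\in L^2(\R^2)$ and $s_1<\dots<s_n<T$. Let $Q$ be $\one(p>y)$ or $\one(p<y)$, and let $f_j\in\cH$ satisfy $\|f_j\|\le1$ and $Qf_j=0$. Set $u_j:=U(T,s_j)f_j$. Then, for all $0<\de<1$ and $\rho>0$,
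\begin{equation}\label{eq:transfer}
\|Qu\|_{\HS}\le\|u\|_{(\de)}+2^{1/\de}\rho^{-1/2}\|V\|_2+2\sup_{|k|\le\rho}\Big(\sum_{j=1}^n\|(e^{ikx}-1)f_j\|^2\Big)^{1/2}.
\end{equation}
\end{prop}

\subsection{The Fermi sea}\label{sec:model}

To avoid infinite determinants we use a finite-dimensional model. Let $V\in C_c^\infty(\R^2)$. For large $L$, let $\cH_L\subset\cH$ be spanned by the orthonormal functions
$$
e_q(x):=L^{-1/2}e^{iqx}\,\one(|x|<L/2)\,,\qquad q\in\tfrac{2\pi}L\big(\Z+\tfrac12\big)\,,\quad|q|\le L\,.
$$
Let $\Pi$ be the orthogonal projection onto $\cH_L$. On $\cH_L$ define $p_Le_q:=qe_q$ and $P:=\one(p_L>0)$. For $k\in\C$, let $W_k(t,s)$ be the propagator on $\cH_L$ generated by
$$
p_L^2+2kp_L+\Pi V(\cdot,t)\Pi\,.
$$
It is entire in $k$ and unitary for real $k$. By Lemma \ref{approx}, as $L\to\infty$,
\begin{equation}\label{conv}
\Pi\to1\,,\qquad P\Pi\to\one(p>0)\,,\qquad W_k(t,s)\Pi\to e^{ik^2(t-s)}e^{-ikx}U(t,s)e^{ikx}
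\end{equation}
strongly, and uniformly for $k$ in compact subsets of $\R$.

We pass to the fermionic Fock space over $\cH_L$, that is, its exterior algebra. We denote by $c^*(\xi)=\xi\wedge\cdot$ and $c(\xi)$ the creation and annihilation operators, which have norm $\|\xi\|$, and by $\Gamma$ and $d\Gamma$ the multiplicative and additive second quantisations. The Fermi sea $\Omega$ is the exterior product of all the $e_q$ with $q>0$. Set
$$
D:=\la\Omega,d\Gamma(p_L)\Omega\ra-d\Gamma(p_L)\,,
$$
and let $A(t)$ be $d\Gamma(p_L^2+\Pi V(\cdot,t)\Pi)$ minus its expectation in $\Omega$. The vector $\Omega$ is the unique state of maximal total momentum. Hence $D\Omega=0$ and $D\ge\pi/L$ on $\Omega^\perp$.

Let $\cW_k(t,s)$ be the propagator generated by $A(t)-2kD$. It equals $\Gamma(W_k(t,s))$ times a non-zero scalar, which has modulus one for real $k$. Along a solution we have $\frac d{dt}\|\Psi\|^2=-4\im k\,\la\Psi,D\Psi\ra$, so that
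\begin{equation}\label{contr}
\|\cW_k(t,s)\|\le1\qquad\text{for }\im k\ge0\,,\ t\ge s\,.
\end{equation}

\subsection{The sum rule}

\begin{lemma}\label{sumrule}
Let $n\ge0$ and $0<s_1<\dots<s_n<T$. Let $X_1,\dots,X_n$ be contractions on the Fock space, independent of $k$, with $X_j\Omega=\Omega$. Set
$$
b(k):=\la\Omega,\cW_k(T,s_n)X_n\cW_k(s_n,s_{n-1})\cdots X_1\cW_k(s_1,0)\Omega\ra\,.
$$
Then for every $\ka_0\ge0$
\begin{equation}\label{eq:sumrule}
\int_\R\log\frac1{|b(k+i\ka_0)|}\,dk\le\frac18\|V\|_2^2\,.
\end{equation}
\end{lemma}

\begin{proof}
The function $b$ is entire, and $|b|\le1$ in the closed upper half-plane by \eqref{contr}. We compute $b(i\ka)$ as $\ka\to\infty$. The error terms may depend on everything except $\ka$.

Write the vector evolved up to time $t$ as $\alpha(t)\Omega+\Phi(t)$ with $\Phi(t)\perp\Omega$, so that $b(i\ka)=\alpha(T)$. A contraction which fixes $\Omega$ leaves $\Omega^\perp$ invariant. Thus at the times $s_j$ the function $\alpha$ is continuous and $\|\Phi\|$ does not increase. At the other times
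$$
\dot\alpha=-i\la A\Omega,\Phi\ra\,,\qquad\dot\Phi=-2\ka D\Phi-i\alpha A\Omega-iA^\perp\Phi\,,
$$
where $A^\perp$ is the compression of $A$ to $\Omega^\perp$. Since $\Phi(0)=0$, $|\alpha|\le1$ and $D\ge\pi/L$ on $\Omega^\perp$, we get $\Phi=O(\ka^{-1})$, and then $\alpha=1+O(\ka^{-1})$. The second equation now gives
$$
\Phi=-\frac1{2\ka}D^{-1}\big(iA\Omega+\dot\Phi\big)+O(\ka^{-2})\,.
$$
We insert this in the first one. The term with $\dot\Phi$ contributes $O(\ka^{-2})$, as one sees by integrating by parts between consecutive $s_j$. Therefore
$$
b(i\ka)=1-\frac1{2\ka}\int_0^T\la A(t)\Omega,D^{-1}A(t)\Omega\ra\,dt+O(\ka^{-2})\,.
$$

The vector $A(t)\Omega$ is a sum of orthogonal states in which one particle has moved from $q>0$ to $q'<0$. On such a state $D=q-q'=2\pi m/L$ with an integer $m\ge1$. Its coefficient has modulus $|V_m(t)|$, where $V_m(t):=L^{-1}\int_{-L/2}^{L/2}V(x,t)e^{2\pi imx/L}dx$. For each $m$ there are at most $m$ such pairs $(q,q')$. Since $V$ is real, Parseval's identity gives
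$$
\la A(t)\Omega,D^{-1}A(t)\Omega\ra\le\frac L{2\pi}\sum_{m\ge1}|V_m(t)|^2\le\frac1{4\pi}\int_\R V(x,t)^2dx\,.
$$
Hence $\lim_{\ka\to\infty}\ka\log(1/|b(i\ka)|)\le\|V\|_2^2/8\pi$. The logarithm of the modulus of a bounded analytic function is majorised by its Poisson integral, so for $\ka>\ka_0$
$$
\frac1\pi\int_\R\frac{\ka-\ka_0}{k^2+(\ka-\ka_0)^2}\log\frac1{|b(k+i\ka_0)|}\,dk\le\log\frac1{|b(i\ka)|}\,.
$$
Multiplying by $\ka$ and applying Fatou's lemma, we obtain \eqref{eq:sumrule}.
\end{proof}

\subsection{Absorbing the packets}

We shall choose $X_j$ so that it absorbs the packet $f_j$. Given a family $u$ with $\|u_j\|\le1$, set
$$
B_j:=1-|u_j\ra\la u_j|\,,\qquad B:=B_n\cdots B_1\,,\qquad w_j:=B_n\cdots B_{j+1}u_j\,,
$$
with $w_n=u_n$. We call $w$ the \emph{damped family} of $u$. Since $1-B_j^2\ge|u_j\ra\la u_j|$, two telescopic sums give
\begin{equation}\label{tele}
1-BB^*\ge\sum_{j=1}^n|w_j\ra\la w_j|\,,\qquad u_j=w_j+\sum_{i>j}\la u_i,u_j\ra\,w_i\,.
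\end{equation}

\begin{lemma}\label{undamp}
For every orthogonal projection $Q$ and every $0<\de<1$,
$$
\|Qu\|_{\HS}^2\le\|u\|_{(\de)}^2+4^{1/\de}\|Qw\|_{\HS}^2\,.
$$
\end{lemma}

\begin{proof}
By \eqref{tele}, $u=wZ$, where $Z$ is triangular with unit diagonal and
$$
Z+Z^*=u^*u+\operatorname{diag}\big(2-\|u_j\|^2\big)\ge1\,.
$$
So the singular values of $Z$ are at least $1/2$ and have product one. If $d$ of them exceed $2^{1/\de}$, then $2^{d/\de}2^{-n}\le1$, that is, $d\le\de n$. The projection $E:=\one(Z^*Z>4^{1/\de})$ thus has rank at most $\de n$, and the claim follows from $\|Qu\|_{\HS}^2=\|QuE\|_{\HS}^2+\|QwZ(1-E)\|_{\HS}^2$.
\end{proof}

\begin{lemma}\label{damped}
In the setting of Proposition \ref{transfer}, let $Q=\one(p>y)$. For real $k$ set $u_j(k):=U(T,s_j)e^{ikx}f_j$, and let $w(k)$ be the damped family of $u(k)$. Then
$$
\int_\R\|\one(p>y+k)\,w(k)\|_{\HS}^2\,dk\le\frac14\|V\|_2^2\,.
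$$
\end{lemma}

\begin{proof}
Translating time, we may assume $s_1>0$. Replacing $f_j$ by $e^{-iyx}f_j$ and translating $k$, we may assume $y=0$. By Lemma \ref{strich} and Fatou's lemma, we may assume $V\in C_c^\infty(\R^2)$.

In the finite model put $\tilde f_j:=(1-P)\Pi f_j$ and $X_j:=\Gamma(1-|\tilde f_j\ra\la\tilde f_j|)$. These are contractions, and they fix $\Omega$ because $P\tilde f_j=0$. For real $k$, let $\tilde B$ and $\tilde w$ be built from the family $\tilde u_j:=W_k(T,s_j)\tilde f_j$, and write $W=W_k(T,0)$. Then $|b(k)|=|\det(P\tilde BWP)|$, the determinant being taken on $\Ran P$. By \eqref{tele},
$$
|b(k)|^2=\det(P\tilde BWPW^*\tilde B^*P)\le\det(P\tilde B\tilde B^*P)\le e^{-\Tr P(1-\tilde B\tilde B^*)P}\le e^{-\|P\tilde w\|_{\HS}^2}\,.
$$
Lemma \ref{sumrule} gives $\int\|P\tilde w\|_{\HS}^2\,dk\le\|V\|_2^2/4$. By \eqref{conv}, $\tilde w_j$ converges to $e^{ik^2(T-s_j)}e^{-ikx}w_j(k)$ as $L\to\infty$. Hence $\|P\tilde w_j\|\to\|\one(p>k)w_j(k)\|$, and Fatou's lemma applies once more.
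\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
By the reflection $x\mapsto-x$ it is enough to treat $Q=\one(p>y)$. By Lemma \ref{damped} there is $k\in[-\rho,0]$ with $\|\one(p>y+k)w(k)\|_{\HS}^2\le\|V\|_2^2/\rho$. Since $Q\le\one(p>y+k)$, Lemma \ref{undamp} yields
$$
\|Qu(k)\|_{\HS}\le\|u(k)\|_{(\de)}+2^{1/\de}\rho^{-1/2}\|V\|_2\,.
$$
Replacing $u(k)$ by $u$ changes each side by at most $\|u(k)-u\|_{\HS}=(\sum_j\|(e^{ikx}-1)f_j\|^2)^{1/2}$.
\end{proof}

\section{Almost orthogonality}\label{sec:orth}

It remains to control the first term on the right of \eqref{eq:transfer}. We show that if a packet crosses a gap in one free time step, then its copies released at successive steps are close to an orthonormal family, whatever their number.

\begin{prop}\label{orth}
For every $\e>0$ there is $\eta_0=\eta_0(\e)>0$ with the following property. Let $h,\ell>0$ and $x_0\in\R$, and let $\psi$ be a unit vector such that
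\begin{equation}\label{cross}
\|\one(x>x_0)\psi\|\le\eta_0\,,\qquad\|\one(x<x_0+\ell)U_0(h)\psi\|\le\eta_0\,,\qquad h\le\eta_0\ell^2\,.
\end{equation}
Let $n\ge1$, $s_j=s_1+(j-1)h$ and $\sqrt h\,\|V\|_2^2\le\eta_0n$. Then for every $t$ there is an orthonormal family $o_1,\dots,o_n$ with
$$
\sum_{j=1}^n\|U(t,s_j)\psi-o_j\|^2\le\e n\,.
$$
\end{prop}

By reflection, the conclusion also holds when it is $\psi(-x)$ that satisfies \eqref{cross}.

We begin with some reductions. Translations and the scaling $V(x,t)\mapsto hV(\sqrt h\,x,ht)$ allow us to take $x_0=0$, $h=1$ and $s_j=j$. Then $\ell^2\ge1/\eta_0$ and $\|V\|_2^2\le\eta_0n$. By unitarity we take $t=0$. By Lemma \ref{strich} we may assume $V\in C_c^\infty(\R^2)$, at the price of an arbitrarily small increase of $\e$.

Let $\eta_0<1/2$, and let $\psi_-$ and $\psi_+$ be the normalisations of $\one(x\le0)\psi$ and $\one(x\ge\ell)U_0(1)\psi$. They lie within $2\eta_0$ of $\psi$ and of $U_0(1)\psi$ respectively. By \eqref{short} there is an absolute constant $C_1$ such that
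\begin{equation}\label{step}
\sum_{j=1}^n\|U(j+1,j)\psi_--\psi_+\|^2\le C_1\eta_0n\,.
\end{equation}
Let $G$ be the Gram matrix of the vectors $U(0,j)\psi_-$, $1\le j\le n$. Our aim is a lower bound for a large principal minor of $G$.

\subsection{The Green matrix}

We use the model of Section \ref{sec:model} on the time interval $[0,n+1]$, with $k$ in the half-strip
$$
\Sigma:=\{k\in\C:\ \ell/8\le\re k\le\ell/4\,,\ \im k\ge0\}\,.
$$
Set $g_-:=\Pi e^{-ikx}\psi_-$ and $g_+:=\Pi e^{i\bar k^2-i\bar kx}\psi_+$. In view of the supports of $\psi_\pm$, for $k\in\Sigma$ we have
\begin{equation}\label{gpm}
\|g_-\|\le1\,,\qquad\|g_+\|\le e^{-(\ell-2\re k)\im k}\le e^{-\ell\im k/2}\,.
\end{equation}
For $1\le i,j\le n$ put $\xi_j:=W_k(0,j)g_-$ and $\zeta_i:=W_k(i+1,0)^*g_+$. Then
\begin{equation}\label{heis}
\cW_k(j,0)\,c^*(\xi_j)=c^*(g_-)\,\cW_k(j,0)\,,\qquad\cW_k(i+1,0)\,c(\zeta_i)=c(g_+)\,\cW_k(i+1,0)\,.
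\end{equation}
For an operator $X$ on the Fock space write $[X]:=\la\Omega,\cW_k(n+1,0)X\Omega\ra$, and let $a(k):=[1]$. This is the function $b$ of Lemma \ref{sumrule} with no insertions, so its zeros are isolated. Away from them we define three $n\times n$ matrices:
$$
S_{ij}:=\frac{[c^*(\xi_j)c(\zeta_i)]}{a(k)}\,,\qquad R^L_{ij}:=\one(i\ge j)\,\la\zeta_i,\xi_j\ra\,,\qquad\cG:=R^L-S\,.
$$

\begin{lemma}\label{wick}
Let $I,J\subset\{1,\dots,n\}$ have $r$ elements each. The function $a\det\cG_{IJ}$ extends to an entire function of $k$, and
\begin{align}
|a\det\cG_{IJ}|&\le e^{-r\ell\im k/2}&&\text{for }k\in\Sigma\,,\label{wick1}\\
|a\det S_{IJ}|^2&\le\det\big(\la\xi_i,\xi_j\ra\big)_{i,j\in J}&&\text{for }k\in\R\,.\label{wick2}
\end{align}
\end{lemma}

\begin{proof}
We use Wick's theorem between two non-orthogonal Slater determinants \cite{BB}, and recall why it holds. The vectors $\Omega$ and $\Omega':=\cW_k(n+1,0)^*\Omega$ are, up to scalars, the Slater determinants of $E:=\Ran P$ and $E':=W_k(n+1,0)^*E$. If $a=\la\Omega',\Omega\ra\ne0$, then $\cH_L=E+E'^\perp=E^\perp+E'$. Hence every creation or annihilation operator is the sum of one which kills $\Omega$ and one whose adjoint kills $\Omega'$. Split in this way the leftmost factor of a product and anticommute its first part to the right. By induction, $[\,\cdot\,]/a$ evaluated on the product is the signed sum over pairings of its values on pairs. Pairs of two creation or two annihilation operators give zero.

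Let $X_{IJ}$ be the product of the $c(\zeta_i)$, $i\in I$, and the $c^*(\xi_j)$, $j\in J$, in the order in which they appear in
$$
c(\zeta_n)\,c^*(\xi_n)\cdots c(\zeta_1)\,c^*(\xi_1)\,.
$$
By the anticommutation relations, $a\cG_{ij}$ equals $[c(\zeta_i)c^*(\xi_j)]$ for $i\ge j$ and $-[c^*(\xi_j)c(\zeta_i)]$ for $i<j$. Wick's theorem therefore gives
$$
a\det\cG_{IJ}=\pm[X_{IJ}]\,,\qquad a\det S_{IJ}=\pm\Big[\prod_{j\in J}c^*(\xi_j)\prod_{i\in I}c(\zeta_i)\Big]\,.
$$
The right-hand sides are entire, because $\xi_j$ is entire in $k$, $\zeta_i$ is entire in $\bar k$, and $c$ is antilinear.

By \eqref{heis}, $\cW_k(n+1,0)X_{IJ}$ is a product of $r$ factors $c^*(g_-)$, $r$ factors $c(g_+)$ and propagators which all run forward in time. So \eqref{wick1} follows from \eqref{contr} and \eqref{gpm}. For real $k$ we have $\|\zeta_i\|\le1$. Moreover the squared norm of $\prod_{j\in J}c^*(\xi_j)$ is the Gram determinant of the $\xi_j$, as one sees by orthogonalising them. This gives \eqref{wick2}.
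\end{proof}

\subsection{Upper and lower bounds for the minors}

We have no useful bound on $R^L$ for complex $k$, so we replace it by its counterpart on the line,
$$
R_{ij}(k):=\one(i\ge j)\,e^{ik^2(i-j)}\la\psi_+,U(i+1,j)\psi_-\ra\,.
$$
By \eqref{conv}, $R^L\to R$ uniformly on $\Sigma\cap\R$ as $L\to\infty$. For $|I|=|J|$ we define
$$
N:=R-\cG\,,\qquad F_{IJ}(k):=a(k)\det N_{IJ}(k)\,.
$$

\begin{lemma}\label{upper}
The function $F_{IJ}$ is entire and bounded on $\Sigma$. It satisfies
\begin{gather}
|F_{IJ}(k)|\le\Big(4+\frac{16}{\ell\im k}\Big)^n\qquad\text{for }k\in\Sigma\setminus\R\,,\label{up1}\\
\limsup_{L\to\infty}\ \sup_{k\in\Sigma\cap\R}|F_{IJ}(k)|^2\le\det G_{JJ}\,.\label{up2}
\end{gather}
\end{lemma}

\begin{proof}
Expanding the determinant of a sum, we have
\begin{equation}\label{expand}
F_{IJ}=\sum_{\substack{I'\subset I,\ J'\subset J\\|I'|=|J'|}}\pm\big(a\det\cG_{I'J'}\big)\det R_{I\setminus I',\,J\setminus J'}\,.
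\end{equation}
There are at most $4^n$ terms. By Lemma \ref{wick}, the factors in brackets are entire and bounded by one on $\Sigma$. On $\Sigma$ we also have $|e^{ik^2}|\le e^{-\ell\im k/4}$. Summing over the diagonals of $R$,
$$
\|R(k)\|\le\sum_{m=0}^{n-1}e^{-m\ell\im k/4}\le\min\Big\{n,\ 1+\frac4{\ell\im k}\Big\}\,.
$$
This proves the boundedness and \eqref{up1}.

By \eqref{expand}, replacing $R$ by $R^L$ changes $F_{IJ}$ by a quantity which tends to zero as $L\to\infty$, uniformly on $\Sigma\cap\R$. After the replacement $F_{IJ}$ becomes $a\det S_{IJ}$, to which \eqref{wick2} applies. By \eqref{conv}, $\xi_j$ converges uniformly to $e^{-ik^2j}e^{-ikx}U(0,j)\psi_-$. The Gram determinant of these vectors, for $j\in J$, is $\det G_{JJ}$.
\end{proof}

\begin{lemma}\label{lower}
Let $0<\de<1/8$ and $\gamma(\de):=\de-\log(1-3\de)+2\de\log(e/2\de)$. There is $y_0>0$, depending only on $\de$, such that the following holds if $\eta_0$ is small enough in terms of $\de$. For every $L$ there are sets $I,J$ with $|I|=|J|\ge(1-2\de)n$ and a point $k_0$ with
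$$
\frac{5\ell}{32}\le\re k_0\le\frac{7\ell}{32}\,,\qquad\im k_0=\frac{y_0}\ell\,,\qquad|F_{IJ}(k_0)|\ge e^{-\gamma(\de)n}\,.
$$
\end{lemma}

\begin{proof}
Fix $y_0$ so large that $e^2\de^{-1}e^{-y_0/2}\le\de$ and $(e^{y_0/4}-1)^{-1}\le\de$. The admissible points $k_0$ form a horizontal segment of length $\ell/16$. By Lemma \ref{sumrule}, one of them satisfies
$$
\log\frac1{|a(k_0)|}\le\frac{2\|V\|_2^2}\ell\le\de n\,,
$$
provided $2\eta_0\le\de$. From now on all matrices are evaluated at this point.

Let $r:=\lfloor\de n\rfloor+1$ and let $\sigma_r$ be the $r$-th largest singular value of $\cG$. The exterior power $\wedge^r\cG$ is a square matrix of size $\binom nr\le(e/\de)^r$ whose entries are the minors of order $r$ of $\cG$. By \eqref{wick1},
$$
\sigma_r^r\le\|\wedge^r\cG\|\le(e/\de)^r\,e^{-ry_0/2}\,e^{\de n}\le\de^r\,.
$$
Thus $\cG$ is the sum of a matrix of norm at most $\de$ and one of rank at most $\de n$.

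The off-diagonal part of $R$ has norm at most $\sum_{m\ge1}e^{-my_0/4}\le\de$. By \eqref{step}, the number of indices with $|R_{jj}-1|>\de$ is at most $C_1\eta_0\de^{-2}n$, which is at most $\de n$ for small $\eta_0$. Altogether, $N-1$ is the sum of a matrix of norm at most $3\de$ and one of rank at most $d:=\lfloor2\de n\rfloor$.

It follows that $N$ has at least $n-d$ singular values not smaller than $1-3\de$, whence $\|\wedge^{n-d}N\|\ge(1-3\de)^n$. The matrix $\wedge^{n-d}N$ has size $\binom nd\le(e/2\de)^{2\de n}$. So one of its entries $\det N_{IJ}$ has modulus at least $(1-3\de)^n(e/2\de)^{-2\de n}$. It remains to multiply by $|a(k_0)|\ge e^{-\de n}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{orth}]
Fix $\de$ and take $y_0$, $k_0$, $I$, $J$ from Lemma \ref{lower}. We use the variable $z=\ell(k-\re k_0)$, in which $k_0$ becomes $iy_0$. The set $\Sigma$ contains the half-strip
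$$
|\re z|\le\Lambda\,,\quad\im z\ge0\,,\qquad\Lambda:=\frac{\ell^2}{32}\ge\frac1{32\eta_0}\,.
$$
The function
$$
\phi(z):=\frac{z-\Lambda}{z-\Lambda+4i}\cdot\frac{z+\Lambda}{z+\Lambda+4i}
$$
has modulus at most one there, and at most $\im z/(\im z+4)$ on the vertical sides. By Lemma \ref{upper}, $\phi^nF_{IJ}$ is analytic and bounded in the half-strip, and bounded by $4^n$ on the vertical sides. On the base it is bounded by $\beta_L:=\sup_{\Sigma\cap\R}|F_{IJ}|$. Let $\varpi$ be the harmonic measure of the vertical sides seen from $iy_0$. The two-constants theorem gives
$$
|\phi(iy_0)|^n\,e^{-\gamma(\de)n}\le\beta_L^{1-\varpi}\,4^{n\varpi}\,.
$$
As $\Lambda\to\infty$ with $y_0$ fixed, $\varpi\to0$ and $|\phi(iy_0)|\to1$. So, if $\eta_0$ is small in terms of $\de$, then $\varpi\le1/2$ and $4^\varpi\le e^\de|\phi(iy_0)|$. Therefore $\beta_L\ge e^{-2(\gamma(\de)+\de)n}$. We let $L\to\infty$ along a sequence on which $I$ and $J$ are constant. By \eqref{up2},
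$$
\det G_{JJ}\ge e^{-4(\gamma(\de)+\de)n}\,.
$$

The eigenvalues $\lambda_i$ of $G_{JJ}$ have sum $|J|$. Since $\log\lambda\le2(\sqrt\lambda-1)$,
$$
\sum_i(\sqrt{\lambda_i}-1)^2\le\sum_i(\lambda_i-1-\log\lambda_i)=-\log\det G_{JJ}\le4(\gamma(\de)+\de)n\,.
$$
If $u:=(U(0,j)\psi_-)_{j\in J}$, the left-hand side equals $\|u-o\|_{\HS}^2$, where $o:=uG_{JJ}^{-1/2}$ is an orthonormal family. We complete $o$ to an orthonormal family indexed by $\{1,\dots,n\}$, which takes at most $2\de n$ further vectors. Recalling that $\|\psi-\psi_-\|\le2\eta_0$, we find
$$
\Big(\sum_{j=1}^n\|U(0,j)\psi-o_j\|^2\Big)^{1/2}\le\Big(2\eta_0+\sqrt{4\gamma(\de)+12\de}\Big)\sqrt n\,.
$$
Since $\gamma(\de)\to0$ as $\de\to0$, it suffices to choose first $\de$ and then $\eta_0$ small.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

We first put Proposition \ref{orth} in a form which is uniform in the momentum $K$.

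\begin{lemma}\label{spread}
Let $\cC$ be a compact subset of the closed unit ball of $\cH$ and let $0<\e<1$. There are $\de\in(0,1)$ and $\eta_1,H>0$, and for each $K\in\R$ a step $h\in(0,H/(1+|K|)]$, with the following property. If $s_j=s_1+(j-1)h$ and $g_j\in\cC$ for $1\le j\le n$, and $\|V\|_2^2\le\eta_1n$, then the vectors $u_j:=U(T,s_j)e^{iKx}g_j$ satisfy
$$
\|u\|_{(\de)}\le3\e\sqrt n\,.
$$
\end{lemma}

\begin{proof}
Suppose that, for a given $K$, we have $h$ and an orthonormal family $\psi_1,\dots,\psi_m$ such that
\begin{itemize}
\item[i)] every vector of $e^{iKx}\cC$ lies within $\e$ of the span of the $\psi_l$;
\item[ii)] each $\psi_l$, or its reflection, satisfies \eqref{cross} with $\eta_0=\eta_0(\e^2/m^2)$ and some $x_0,\ell$.
\end{itemize}
Let $\de\le\e^2/m^2$ and $\sqrt h\,\eta_1\le\eta_0$. By Proposition \ref{orth}, each family $(U(T,s_j)\psi_l)_j$ has seminorm at most $2\e\sqrt n/m$. We expand $e^{iKx}g_j$ along the $\psi_l$. The coefficients have modulus at most one and the remainder has norm at most $\e$. This gives $\|u\|_{(\de)}\le3\e\sqrt n$.

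We arrange i) and ii) in two regimes, with $m$ independent of $K$ and $(1+|K|)h$ bounded in each of them. The constants $\de$ and $\eta_1$ can then be chosen to serve both.

\emph{Large $|K|$.} Choose an orthonormal family $\chi_1,\dots,\chi_m$, supported in some interval $[-d,d]$, whose span is within $\e$ of every vector of $\cC$. Set $\psi_l:=e^{iKx}\chi_l$ and $h:=2d/|K|$. By reflection we consider $K>0$. Then
$$
|(U_0(h)\psi_l)(x)|=|(U_0(h)\chi_l)(x-4d)|\,,
$$
and $U_0(h)\chi_l\to\chi_l$ as $h\to0$. So there is $K_0\ge1$ such that \eqref{cross} holds, with $x_0=d$ and $\ell=2d$, for all $K\ge K_0$.

\emph{Bounded $|K|$.} The set $\{e^{iKx}g:\ |K|\le K_0,\ g\in\cC\}$ is compact. Hence i) holds for all $|K|\le K_0$ with a single orthonormal family, each member of which has Fourier transform supported in $[q_0,\infty)$ or in $(-\infty,-q_0]$, for some $q_0>0$. By reflection we consider the first case, and take $x_0=\ell=q_0h/2$. As $h\to\infty$ we have $h/\ell^2\to0$ and $\|\one(x>x_0)\psi_l\|\to0$. Moreover, by Lemma \ref{half},
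$$
\|\one(x<q_0h)U_0(h)\psi_l\|=\|\one(x+2hp<q_0h)\psi_l\|\longrightarrow\|\one(p<q_0/2)\psi_l\|=0\,.
$$
So ii) holds for one large $h$, independent of $K$.
\end{proof}

\subsection{Arbitrary time dependence}

\begin{proof}[Proof of the Theorem]
We set $V=0$ outside $0\le t\le T$. We take $0<\e<1$ and prove \eqref{main} with $84\e^2$ in place of $\e$. We do so for the projections
$$
Q=\one(x+2rp>y)\,,\qquad r>0\,,\ y\in\R\,,
$$
with $\eta$ independent of $r$ and $y$. This is enough, because by Lemma \ref{half} both $\one(x>y)$ and $\one(p>y)$ are strong limits of such projections.

Let $t_*:=T+r$ and $Q_s:=Q^0(T,s)=\one(x+2(t_*-s)p>y)$. The integrand in \eqref{main} equals
\begin{equation}\label{two}
\|Q\,U(T,s)(1-Q_s)\f_K\|^2+\|(1-Q)\,U(T,s)Q_s\f_K\|^2\,.
\end{equation}
We estimate the first term. The second is treated in the same way, with the other half-line in Proposition \ref{transfer}.

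Let $\cC$ be the set of the vectors $\one(x\cos\vartheta+p\sin\vartheta>y')\f$ with $\vartheta\in[0,2\pi]$ and $y'\in[-\infty,\infty]$. It depends only on $\f$, it is compact by Lemma \ref{half}, and $(1-Q_s)\f_K\in e^{iKx}\cC$. Take $\de,\eta_1,H,h$ from Lemma \ref{spread}. The function
$$
\Delta(\lambda):=\sup\big\{\|(e^{ikx}-1)g\|:\ |k|\le\lambda,\ g\in\cC\big\}
$$
is bounded by $2$ and tends to zero with $\lambda$. We fix $\rho>0$ and then $\eta>0$ so that
\begin{equation}\label{choice}
\int_0^1\Delta(\rho/\lambda)^2\,d\lambda\le\e^2\,,\qquad2H\eta\le\min\big\{\eta_1,\ 4^{-1/\de}\rho\,\e^2\big\}\,.
\end{equation}

For $s\in[0,h)$, let $s_1<\dots<s_n$ be the points of $s+h\Z$ in $[0,T)$, where $n=n(s)$. Suppose $n\ge1$. Then $T\le2nh$, and \eqref{hyp} gives $\|V\|_2^2\le2H\eta n$. Set
$$
f_j:=(1-Q_{s_j})\f_K\,,\qquad u_j:=U(T,s_j)f_j\,.
$$
We apply the lens transformation $Y_t$ of Lemma \ref{lens}. It maps $Q_t$ to the fixed projection $\one(p>y/2)$, and $V$ to a potential of squared norm at most $t_*\|V\|_2^2$. We use Proposition \ref{transfer} for this potential and the vectors $Y_{s_j}f_j$, with $\rho t_*$ in place of $\rho$. In the original variables, multiplication by $e^{ikx}$ at time $s_j$ becomes multiplication by $e^{ikx/(t_*-s_j)}$, and $t_*/(t_*-s_j)\le T/(T-s_j)$. We obtain
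$$
\|Qu\|_{\HS}\le\|u\|_{(\de)}+2^{1/\de}\rho^{-1/2}\|V\|_2+2\Big(\sum_{j=1}^n\Delta\Big(\frac{\rho T}{T-s_j}\Big)^2\Big)^{1/2}.
$$
By Lemma \ref{spread} and \eqref{choice},
$$
\sum_{j=1}^n\|Qu_j\|^2\le27\e^2n+3\e^2n+12\sum_{j=1}^n\Delta\Big(\frac{\rho T}{T-s_j}\Big)^2,
$$
which is trivially true for $n=0$ as well. We integrate over $s\in[0,h)$. The sums over $j$ become integrals over $[0,T]$, and $\int_0^hn(s)\,ds=T$. By \eqref{choice}, the integral of the first term of \eqref{two} over $[0,T]$ is at most $42\e^2T$.
\end{proof}

\subsection{The quasi-periodic case}

Let $M$ be the squared norm of $v$ in $L^2(\R\times\TT^\nu)$.

\begin{proof}[Proof of the Corollary, part (a)]
By reflection we take $K>0$. The left-hand side of \eqref{hyp}, computed for $V_\theta$, has mean $M$. So \eqref{hyp} fails on a set of phases of measure at most $M/(\eta K)$. The integrand in \eqref{main} never exceeds one, and $U_\theta(T,s)=U_{\theta+\omega s}(T-s,0)$. Hence the Theorem implies
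\begin{equation}\label{stat}
\lim_{K\to\infty}\int_{\TT^\nu}d\theta\,\frac1T\int_0^T\big(\|QU_\theta(t,0)\f_K\|-\|QU_0(t)\f_K\|\big)^2dt=0
\end{equation}
for $Q=\one(x>y)$ and $Q=\one(x<y)$, uniformly in $T$ and $y$.

Put $y_i:=i\de KT/2$ for the integers $-1\le i\le4/\de+2$. If $0\le t\le T$ and $y_i\le2Kt<y_{i+1}$, then
$$
\{|x-2Kt|>\de KT\}\subset\{x<y_{i-1}\}\cup\{x>y_{i+2}\}\subset\{|x-2Kt|>\de KT/2\}\,.
$$
The mass of $U_0(t)\f_K$ in the last set is $\|\one(|x+2tp|>\de KT/2)\f\|^2$. This tends to zero as $K\to\infty$, uniformly for $T\ge1$ and $0\le t\le T$: for a Schwartz function by Chebyshev's inequality, and in general by density. Part (a) now follows from \eqref{stat}, used for the finitely many levels $y_i$.
\end{proof}

\begin{rmk}
Only stationarity in time was used. Part (a) therefore holds for every stationary random potential such that $\int V(x,0)^2dx$ has finite expectation.
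\end{rmk}

\begin{proof}[Proof of the Corollary, part (b)]
Fix $0<\e<1$, let $\eta_0=\eta_0(\e^2)$, and fix a unit vector $\chi$ supported in $[-1,0]$. For an integer $m$ set $h:=\tau/m$ and $\psi:=e^{ix/h}\chi$. Then $|(U_0(h)\psi)(x)|=|(U_0(h)\chi)(x-2)|$. So for large $m$ condition \eqref{cross} holds with $x_0=0$ and $\ell=1$. Define $F_l(\theta):=U_\theta(0,lh)\psi$ for $0\le l<m$, and note that
$$
(\cU^{-j}F_l)(\theta)=U_\theta\big(0,(jm+l)h\big)\psi\,.
$$

Let $r\ge1$ be an integer, $n:=rm$, and let $G(\theta)$ be the Gram matrix of these vectors for $0\le j<r$ and $0\le l<m$. Only the restriction of $V_\theta$ to $[0,r\tau]$ matters, and its squared norm has mean $nhM$ over $\TT^{\nu-1}$. Proposition \ref{orth} thus applies outside a set of phases of measure at most $h^{3/2}M/\eta_0$. This is less than $\e$ for large $m$, independently of $r$. For families $u,o$ of $n$ unit vectors we have
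$$
\|u^*u-o^*o\|_1\le2\sqrt n\,\|u-o\|_{\HS}\,.
$$
So $\|G(\theta)-1\|_1\le2\e n$ outside the exceptional set, while $\|G(\theta)-1\|_1\le2n$ always. It follows that
\begin{equation}\label{toep}
\Big\|\int G(\theta)\,d\theta-1\Big\|_1\le4\e\,rm\,.
\end{equation}

Let $\mu$ be the $m\times m$ matrix spectral measure of $\cU$ for the vectors $F_l$, let $\lambda$ be the Haar measure of the unit circle, and put $\sigma:=\mu-\lambda\cdot1$. The matrix in \eqref{toep} is the block Toeplitz matrix
$$
\mathcal T_r(\sigma):=\Big(\int z^{i-j}d\sigma(z)\Big)_{0\le i,j<r}\,.
$$
If $f$ is a matrix trigonometric polynomial with $\sup_z\|f(z)\|\le1$, then $\|\mathcal T_r(f\lambda)\|\le1$, and a direct computation gives
$$
\lim_{r\to\infty}\frac1r\Tr\big(\mathcal T_r(f\lambda)\mathcal T_r(\sigma)\big)=\int\Tr(f\,d\sigma)\,.
$$
By \eqref{toep} and duality, the total variation of $\sigma$ in the trace norm is at most $4\e m$. In particular, the density $\mu'$ of the absolutely continuous part of $\mu$ satisfies $\int\|\mu'-1\|_1\,d\lambda\le4\e m$.

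For almost every $z$, the multiplicity of the absolutely continuous part of $\cU$ is at least the rank of $\mu'(z)$, hence at least $m-\|\mu'(z)-1\|_1$. It is therefore at least $m/2$ outside a set of measure at most $8\e$. We let $m\to\infty$ and then $\e\to0$.
\end{proof}

\appendix

\section{Some properties of the propagator}\label{app}

We gather here four standard facts, with short proofs.

\begin{lemma}\label{strich}
For $V\in L^2(\R^2)$, equation \eqref{eq} has a unitary propagator. For fixed $s,t$, the map $V\mapsto U(t,s)$ is continuous from $L^2(\R^2)$ to the operator norm. There is an absolute constant $C$ such that, for $s<t$,
\begin{equation}\label{short}
\|U(t,s)-U_0(t-s)\|\le C\,(t-s)^{1/4}\,\|V\|_{L^2(\R\times[s,t])}\,.
\end{equation}
\end{lemma}

\begin{proof}
The one-dimensional Strichartz estimate states that $\|\int U_0(-t)F(t)\,dt\|\le C\|F\|_{L^{4/3}_tL^1_x}$ (see \cite{Y2}). On $[s,t]$, H\"older's inequality gives
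$$
\|V\psi\|_{L^{4/3}_tL^1_x}\le(t-s)^{1/4}\,\|V\|_{L^2(\R\times[s,t])}\,\sup_{s\le t'\le t}\|\psi(t')\|\,.
$$
So Duhamel's equation is solved by a Neumann series in $C([s,t];\cH)$ on intervals whose length depends only on $\|V\|_2$, and the solution operator is continuous in $V$. Longer intervals are reached by composition. Unitarity is classical for $V\in C_c^\infty$ and passes to the limit. Using it in Duhamel's equation we get \eqref{short}.
\end{proof}

\begin{lemma}\label{approx}
For $V\in C_c^\infty(\R^2)$ the limits \eqref{conv} hold strongly, uniformly for $k$ in compact subsets of $\R$.
\end{lemma}

\begin{proof}
Let $\phi_L$ be uniformly bounded functions converging locally uniformly to a piecewise continuous function $\phi$. For $f,g\in C_c^\infty(\R)$ and large $L$,
$$
\la g,\phi_L(p_L)\Pi f\ra=\frac{2\pi}L\sum_{|q|\le L}\phi_L(q)\,\overline{\hat g(q)}\,\hat f(q)\,,
$$
where $\hat f$ is the unitary Fourier transform. This is a Riemann sum, and it tends to $\la g,\phi(p)f\ra$. The same argument for $|\phi_L|^2$ gives the convergence of the norms. So $\phi_L(p_L)\Pi\to\phi(p)$ strongly, which proves the first two limits.

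Now let $k_L\to k$ be real and take $\phi_L(q)=e^{-it(q^2+2k_Lq)}$. Since $V$ is bounded, we may pass to the limit term by term in the Dyson series of $W_{k_L}(t,s)\Pi$. The result is the propagator generated by $p^2+2kp+V=e^{-ikx}(p^2+V)e^{ikx}-k^2$. Uniformity follows because the sequence $k_L$ is arbitrary.
\end{proof}

\begin{lemma}\label{half}
The projection $\one(x\cos\vartheta+p\sin\vartheta>y)$ is strongly continuous in $(\vartheta,y)\in\R\times[-\infty,\infty]$.
\end{lemma}

\begin{proof}
It is obtained by conjugating $\one(x>y)$, which is strongly continuous in $y$, with the strongly continuous unitary group $e^{i\vartheta(p^2+x^2)/2}$.
\end{proof}

The last fact is the classical lens, or pseudo-conformal, transformation.

\begin{lemma}\label{lens}
Let $V\in L^2(\R^2)$ vanish outside $0\le t\le T$ and let $t_*>T$. For $0\le t\le T$ and $\sigma:=t_*-t$, define a unitary operator $Y_t$ and a potential $\tilde V$ by
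$$
(Y_tf)(x):=\sqrt\sigma\,e^{i\sigma x^2/4}f(\sigma x)\,,\qquad\tilde V(x,1/\sigma):=\sigma^2V(\sigma x,t)\,,
$$
with $\tilde V=0$ at all other times. Let $\tilde U$ be the propagator of $\tilde V$. Then $\|\tilde V\|_2^2\le t_*\|V\|_2^2$ and
$$
Y_tU(t,s)Y_s^{-1}=\tilde U\Big(\frac1{t_*-t},\frac1{t_*-s}\Big)\,,\qquad Y_t^{-1}pY_t=\frac{x+2\sigma p}2\,,\qquad Y_t^{-1}xY_t=\frac x\sigma\,.
$$
\end{lemma}

\begin{proof}
A change of variables gives $\|\tilde V\|_2^2=\iint(t_*-t)V^2\,dx\,dt$, and the last two identities are immediate. If $\psi(x,t)=\sigma^{-1/2}e^{-ix^2/4\sigma}\,\tilde\psi(x/\sigma,1/\sigma)$, then
$$
(i\partial_t+\partial_x^2)\psi=\sigma^{-5/2}e^{-ix^2/4\sigma}\,\big((i\partial_t+\partial_x^2)\tilde\psi\big)(x/\sigma,1/\sigma)\,.
$$
This proves the first identity for $V\in C_c^\infty(\R\times(0,T))$, and Lemma \ref{strich} extends it to all $V$.
\end{proof}

\end{document}
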